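\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[totalwidth=450pt, totalheight=650pt]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\gh}{\hat{g}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Local Borg--Mar\v{c}enko Theorem for the Calder\'on Problem}
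\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Dirichlet-to-Neumann map of a Riemannian manifold of dimension at least three is the initial value of an ill-posed Riccati equation for pseudodifferential operators. We prove Street's conjecture that this equation has uniqueness. More precisely, we extend Simon's local Borg--Mar\v{c}enko theorem to arbitrary smooth metrics: two metrics agree down to depth $a$ if and only if the difference of the initial values is controlled by harmonic functions at depth $a$. A version for general regions locates, by an operator inequality, the outer support of any smooth anisotropic perturbation. We also show that the analogous equations of degree $m\geq 3$ do not have uniqueness.
\end{abstract}

\section{Introduction}
Let $N$ be a compact manifold without boundary, of dimension $n\geq 2$. Let $g(t)$ be a smooth family of metrics on $N$, with volume density $\varrho(t)$. This paper concerns the equation
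\begin{equation}\label{EqnRic}
\frac{\partial}{\partial t}\Gamma=\varrho\,(\varrho^{-1}\Gamma)^2+\varrho\,\Delta_{g(t)},
\end{equation}
where $\Gamma(t)$ is a pseudodifferential operator with principal symbol $\varrho|\xi|_{g(t)}$. This symbol determines $g(t)$, so $\Gamma$ is the only unknown. One obtains a solution by stripping layers off a Riemannian manifold with boundary $N$ and recording the Dirichlet-to-Neumann maps. Street \cite{St} conjectured that \eqref{EqnRic} has uniqueness, and proved uniqueness and stability for a commutative model of it. We prove the conjecture, and we determine exactly how much of $\Gamma(0)$ is needed to know $g(t)$ for $0\leq t\leq a$. Two special cases show the form of the answer.

\begin{example}[A cylinder]
Let $g_0$ be a metric on $N$ and $D=\sqrt{-\Delta_{g_0}}$. If densities are measured against that of $g_0$, the constant family $D$ solves \eqref{EqnRic}. Let $\Gamma$ be any other solution. Its metric equals $g_0$ for $0\leq t\leq a$ if and only if
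\[
|\langle(\Gamma(0)-D)f,h\rangle|\leq C\|e^{-aD}f\|\,\|e^{-aD}h\|,\quad \forall f,h.
\]
If $N$ is a flat torus and $\Gamma(0)$ is a Fourier multiplier $M(\xi)$, the condition reads $M(\xi)=|\xi|+O(e^{-2a|\xi|})$. This is the condition in Simon's local Borg--Mar\v{c}enko theorem \cite{Si}. Our result needs no symmetry and no analyticity.
\end{example}

\begin{example}[A ball]
Let $M$ be a compact Riemannian manifold with boundary $S^n$ and Dirichlet-to-Neumann map $\Lambda$. Let $\Lambda_0$ be the map of the Euclidean unit ball, and let $0<\rho<1$. The shell $\{\rho<|x|\leq 1\}$ embeds isometrically in $M$, fixing $S^n$, if and only if for each $\rho'>\rho$,
\[
|\langle(\Lambda-\Lambda_0)Y_k,Y_l\rangle|\leq C_{\rho'}(\rho')^{k+l}
\]
for all normalized spherical harmonics $Y_k,Y_l$ of degrees $k,l$.
\end{example}

In general, we prove the following.
\begin{itemize}
\item (Uniqueness without existence) $\Gamma(0)$ determines $\Gamma(t)$ for all $t$. On the other hand, a smoothing perturbation of $\Gamma(0)$ of rank one can destroy existence.
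\item (Local Borg--Mar\v{c}enko theorem) Both examples remain true when the cylinder or the ball is replaced by an arbitrary smooth metric. In the second, the shell may be replaced by any connected neighborhood of the boundary.
\item (Other polynomials) If the square in \eqref{EqnRic} is replaced by a higher power, uniqueness fails.
\end{itemize}

\subsection{Motivation and relation to the Calder\'on problem}
Street's conjecture was motivated by the smooth anisotropic Calder\'on problem, whose solution has recently been announced by OpenAI \cite{OA}. That theorem concerns two compact manifolds with \emph{equal} boundary data. It leaves two questions. First, a solution of \eqref{EqnRic} need not come from a manifold: its terminal value acts as an unknown nonlocal boundary condition, which need not be self-adjoint. Second, when the data are \emph{not} equal, one wants to read off from their difference where the metrics begin to differ.

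The main idea is to replace the equality of two Green's functions by the existence of one kernel $K(x,y)$, harmonic in $x$ for the first metric and in $y$ for the second. We show that such a kernel, even a local one, forces the metrics to agree across a hypersurface. A difference of boundary data which is controlled at positive depth can be absorbed into $K$, and this control survives as layers are stripped off. The local step follows the strategy of \cite{OA}, as explained in Section \ref{SecPast}, but we use no result from that paper.

\subsection{Selected Notation}
\begin{itemize}
\item Metrics are smooth, $\Delta_g\leq 0$, and $d=n+1\geq 3$. We set $\alpha=(d-2)/2$.
\item $\Psi^k$ denotes the pseudodifferential operators of order $k$.
\item We fix a smooth positive density on $N$. It turns $\varrho$ into a function, and defines the bilinear pairing $\langle\cdot,\cdot\rangle$, the $L^2$ norm $\|\cdot\|$, and the transpose $\Gamma^{\top}$.
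\item $A\lesssim B$ stands for $A\leq CB$, and $A\approx B$ for $A\lesssim B\lesssim A$.
\item We freely use unique continuation for second order elliptic equations with smooth real coefficients, both from open sets and from Cauchy data.
\end{itemize}

\section{Statement of Results}
A \emph{solution} of \eqref{EqnRic} is a smooth map $\Gamma:[0,\epsilon]\to\Psi^1(N)$ which satisfies the equation and has principal symbol $\varrho|\xi|_{g(t)}$ for a smooth family of metrics $g(t)$. For $s\leq t$, let $U(t,s)$ be the propagator of the parabolic equation
\[
\partial_tu=-\varrho^{-1}\Gamma u.
\]
It is bounded on each Sobolev space, and smoothing when $s<t$. The function $U(t,0)f$ is harmonic for $dt^2+g(t)$; see \eqref{EqnFactor}. The transpose $\Gamma^\top$ is a solution with the same metric, and we write $\widetilde U(t,s)$ for its propagator. For Dirichlet-to-Neumann maps, $\widetilde U=U$.

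\subsection{Uniqueness without Existence}
Let $\Gamma_1,\Gamma_2$ be solutions on $[0,\epsilon]$, with metrics $g_1(t),g_2(t)$. The first result is \cite[Conjecture B.1]{St}.

\begin{thm}[Uniqueness]\label{ThmUnique}
If $\Gamma_1(0)=\Gamma_2(0)$, then $\Gamma_1(t)=\Gamma_2(t)$ for all $t\in[0,\epsilon]$.
\end{thm}

It follows from our main theorem. Note that the test \eqref{EqnTest} involves only the datum $\Gamma_1(0)$ and the reference solution $\Gamma_2$.

\begin{thm}[Local Borg--Mar\v{c}enko theorem]\label{ThmBM}
Let $a\in(0,\epsilon]$. Then $g_1(t)=g_2(t)$ for $0\leq t\leq a$ if and only if
\begin{equation}\label{EqnTest}
|\langle(\Gamma_1(0)-\Gamma_2(0))f,h\rangle|\lesssim\|U_2(a,0)f\|\,\|\widetilde U_2(a,0)h\|,\quad f,h\in C^\infty(N).
\end{equation}
\end{thm}

If the exact depth is not wanted, control in one variable is enough.

\begin{thm}\label{ThmOneSided}
We have $g_1(t)=g_2(t)$ for all small $t$ if and only if, for some $a>0$,
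\begin{equation}\label{EqnOneSided}
\|(\Gamma_1(0)-\Gamma_2(0))f\|\lesssim\|U_2(a,0)f\|,\quad f\in C^\infty(N).
\end{equation}
\end{thm}

\begin{cor}[Non-existence]\label{CorNonExist}
Let $\Gamma$ be a solution. There is $\psi\in C^\infty(N)$ such that, for all $\phi$ outside a meagre subset of $C^\infty(N)$, the operator $\Gamma(0)+\langle\cdot,\psi\rangle\phi$ is not the initial value of a solution on any interval.
\end{cor}

\subsection{General Regions}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be compact connected Riemannian manifolds of dimension $d\geq 3$, with the same boundary $N\neq\emptyset$. Let $u^j_f$ be the harmonic extension of $f$ to $M_j$, and define $\Lambda_j$ by $\langle\Lambda_jf,h\rangle=\int_{M_j}g_j(\nabla u_f^j,\nabla u_h^j)\,dV_{g_j}$.

\begin{thm}[Support theorem]\label{ThmSupport}
Let $Z$ be a compact subset of the interior of $M_2$ such that $\Omega=M_2\setminus Z$ is connected. The following are equivalent.
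\begin{enumerate}[(i)]
\item There is an isometric embedding of $\Omega$ into $M_1$ which is the identity on $N$.
\item For each open $O\supseteq Z$ there is $C_O$ with
\[
|\langle(\Lambda_1-\Lambda_2)f,f\rangle|\leq C_O\|u_f^2\|_{L^2(O)}^2,\quad\forall f\in C^\infty(N;\R).
\]
\end{enumerate}
\end{thm}

The case $Z=\emptyset$ is uniqueness in the anisotropic Calder\'on problem with full data.

\subsection{Other Polynomials}
It is suggested in \cite[Remark B.2]{St} that the conjecture has versions for other polynomials whose leading symbols cancel. The most direct versions are
\begin{equation}\label{EqnDegM}
\frac{\partial}{\partial t}\Gamma=\varrho\,(\varrho^{-1}\Gamma)^m-\varrho\,(-\Delta_{g(t)})^{m/2},
\end{equation}
with solutions defined as before. Among these, only $m=2$ has uniqueness.

\begin{thm}\label{ThmDegM}
Let $m\geq 3$ be an integer and $N=S^n$. For all small $\epsilon>0$, \eqref{EqnDegM} has two solutions on $[0,\epsilon]$ with the same initial value and different metrics.
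\end{thm}

\section{Inverse problems and past work}\label{SecPast}
\subsection{Inverse Spectral Theory}
Simon \cite{Si} proved that two potentials on the half-line agree on $[0,a]$ exactly when their $m$-functions at $-\kappa^2$ differ by $O(e^{-2b\kappa})$ for every $b<a$. Street \cite{St} extended the sufficiency of such a condition to a class of nonlinear equations which includes the translation invariant case of \eqref{EqnRic}. He later showed that uniqueness in this model can fail when the coefficients are merely smooth in the inverse frequency \cite{St2}. The earlier results of Simon's type for Dirichlet-to-Neumann maps that we know of rely on separation of variables; see \cite{DKN,DMMN}.

\subsection{The Calder\'on Problem}
Lee and Uhlmann \cite{LU} showed that the symbol of the Dirichlet-to-Neumann map determines the Taylor series of the metric at the boundary. Inequalities like (ii) of Theorem \ref{ThmSupport} underlie the monotonicity method \cite{HU}, where the perturbation is assumed to have a definite sign near the edge of its support. We make no such assumption.

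The closest work is \cite{OA}. We take from it the following plan: extend a mixed Green's kernel towards the diagonal, take its flux through shrinking spheres, bound the flux by comparing raising and lowering operators on spherical harmonics, and close a continuity argument by interpolation. The local theorem of \cite{OA} assumes that the Dirichlet Green's functions of two compact manifolds, and a family of harmonic functions, agree on one side of a hypersurface. Theorem \ref{ThmLocal} assumes only a local mixed kernel, and builds the coordinates from the kernel itself. We work with the unit spheres of a negatively curved conformal metric. The extension then follows from convexity, and the bound from an identity of Pestov type (cf.\ \cite{PSU}).

Our global continuation uses the embedding by Green's functions from \cite{LTU}. The proof of Theorem \ref{ThmDegM} uses the moment method of \cite{FR}.

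\section{Separate Solutions}
Let $P_1,P_2$ be second order elliptic operators with smooth real coefficients on a ball $B\subset\R^d$ centered at $0$. On functions $K(x,y)$, the operator $P_1$ acts in $x$ and $P_2$ acts in $y$. We call $K$ a \emph{separate solution} if $P_1K=P_2K=0$. Since $P_1+P_2$ is elliptic, separate solutions are smooth and have unique continuation.

A function $\phi$ is a \emph{Carleman weight} for $P_j$ at a point if $\nabla\phi\neq 0$ and
\begin{equation}\label{EqnWeight}
\Hess\phi(e,e)+\Hess\phi(e',e')>0\quad\text{for }e=\nabla\phi/|\nabla\phi|\text{ and all unit }e'\perp e,
\end{equation}
in the metric given by the principal symbol of $P_j$. The condition is open and conformally invariant. If $\nabla\psi\neq0$, it holds for $e^{M\psi}$ when $M$ is large. If it holds on the closure of a bounded open set $D$, then by \cite[Theorem 8.3.1]{Ho},
\begin{equation}\label{EqnCarleman}
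\|e^{\tau\phi}v\|_{L^2}\lesssim\|e^{\tau\phi}P_jv\|_{L^2},\quad v\in C_c^\infty(D),\ \tau\geq\tau_0.
\end{equation}

\begin{lemma}\label{LemmaSep}
Let $\phi_j$ be a Carleman weight for $P_j$ on $\overline{D_j}$. Set $D=D_1\times D_2$ and $\Phi=\phi_1(x)+\phi_2(y)$. Let $K\in C^\infty(D)$, put $\Sigma=\supp P_1K\cup\supp P_2K$, and suppose $\Sigma\cap\{\Phi\geq0\}$ is compact in $D$. Then there is a separate solution on $\{\Phi>0\}$ which equals $K$ where $\Phi>\max(0,\sup_\Sigma\Phi)$.
\end{lemma}
\begin{proof}
Take $\theta\in C_c^\infty(D)$ equal to $1$ near $\Sigma\cap\{\Phi\geq 0\}$, and set $f_j=\theta P_jK$. Then $f_j=P_jK$ on $\{\Phi>0\}$, so $e=P_2f_1-P_1f_2$ vanishes there. With $\|v\|_\tau=\|e^{\tau\Phi}v\|_{L^2(D)}$, we get $\|e\|_\tau\lesssim 1$.

By \eqref{EqnCarleman}, the closure of $P_j|_{C_c^\infty(D_j)}$ in $L^2(e^{2\tau\phi_j})$ is injective with closed range. Let $\Pi_j$ be the orthogonal projection onto the range, and let $Q_j$ be the left inverse with $P_jQ_j=\Pi_j$. These operators are bounded uniformly in $\tau$, and those acting in different variables commute. Set $w_\tau=Q_1f_1$. Since $(1-\Pi_1)P_1f_2=0$,
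\[
f_1-P_1w_\tau=(1-\Pi_1)Q_2P_2f_1=Q_2(1-\Pi_1)e,\qquad P_2w_\tau-f_2=Q_1e.
\]
Thus $\|P_jw_\tau-f_j\|_\tau\lesssim1$, and \eqref{EqnCarleman} gives $\|w_{\tau+1}-w_\tau\|_\tau\lesssim 1$. As $\tau\to\infty$ through the integers, $w_\tau$ therefore converges locally in $L^2$ on $\{\Phi>0\}$, to a function $w$ with $P_jw=f_j$. Since $\|w_\tau\|_\tau\lesssim\|f_1\|_\tau$, we have $w=0$ where $\Phi>\sup_\Sigma\Phi$. The desired solution is $K-w$.
\end{proof}

\begin{cor}\label{CorHartogs}
Let $\phi_1,\phi_2$ be Carleman weights at $x_0,y_0$ which vanish at these points. A separate solution $K$ defined on $\{\Phi>0\}$ near $q=(x_0,y_0)$ extends to a neighborhood of $q$.
\end{cor}
\begin{proof}
Let $D_j$ be small balls of radius $b$ about $x_0,y_0$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Fix a small $\delta>0$ and then a much smaller $\eta>0$. Apply Lemma \ref{LemmaSep} to $\chi(\Phi/\eta)K$ and the weight $\Phi'=\Phi-\delta|\cdot-q|^2+2\eta$. On $\Sigma$ we have $\Phi'\leq4\eta-\delta|\cdot-q|^2$, so the hypothesis holds. We obtain a separate solution on $\{\Phi'>0\}\ni q$ which equals $K$ where $\Phi'>4\eta$. Starting near $q$, move a distance $b/2$ in the direction $\nabla\Phi(q)$. Both $\Phi$ and $\Phi'$ increase, and we end in $\{\Phi'>4\eta\}$. By unique continuation, the new solution equals $K$ on $\{\Phi>0\}$ near $q$.
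\end{proof}

\begin{cor}\label{CorCross}
Let $E=B\cap\{x_d<0\}$, and let $K$ be a separate solution on $(E\times B)\cup(B\times E)$ minus the diagonal. There are $c>0$ and a smaller ball $B'$ about $0$ such that $K$ extends to
\[
\{(x,y)\in B'\times B':x\neq y,\ \min(x_d,y_d)<c|x-y|\}.
\]
\end{cor}
\begin{proof}
Rescale by a small factor $\ell$ about a point $x_0\in\{x_d=0\}$ near $0$. The operators become close to fixed constant coefficient operators. We claim that each unit vector $y_0$ has a neighborhood $W$, and that there is a ball $V$ about $0$, such that $K$ extends from $(V\cap E)\times W$ to $V\times W$, with $V,W$ independent of $x_0,\ell$.

Take a smoothly embedded closed ball $\sB\not\ni0$ whose interior contains $y_0$ and meets $E$. Take $\psi$ positive inside $\sB$ and zero on $\partial\sB$, with just one critical point, which lies in $E$. Let $D_2$ be the interior of $\sB$ minus a small closed ball in $E$ about this point, not containing $y_0$. Let $D_1=\{|x|<\delta\}$, with $\delta$ small. For large $M$,
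\[
\phi_1=A\big(e^{-M(x_d+|x|^2)}-1\big),\qquad\phi_2=e^{M\psi}-e^{M\psi(y_0)/2}
\]
are Carleman weights for all the rescaled operators. Multiply $K$ by a cutoff which vanishes where $x_d,y_d\geq-\eta$ and equals $1$ where $\min(x_d,y_d)\leq-2\eta$. Choose $A$ large and then $\eta$ small. Then $\Phi<0$ on $\Sigma$ near $\partial D$, and $\Phi(-\frac\delta2e_d,y_0)>\sup_\Sigma\Phi$. Also $\Phi(0,y_0)>0$, and $\Phi$ increases as $x_d$ decreases. The claim follows from Lemma \ref{LemmaSep} and unique continuation in $x$.

By compactness one $V$ serves for all $y_0$. Undo the scaling. The extensions agree on overlaps, because a nonempty intersection of two balls centered on $\{x_d=0\}$ is convex and meets $E$. This extends $K$ to $\{x_d<c|x-y|\}$. In the same way it extends to $\{y_d<c|x-y|\}$. The two extensions agree, as one sees by translating $x$ and $y$ together in the direction $-e_d$.
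\end{proof}

\section{An Estimate on Spheres}\label{SecSphere}
Let $\Sp$ be the unit sphere in $\R^d$. Identify each function on $\Sp$ with its harmonic extension to the unit ball, with variable $w$. The operators $\partial_i=\partial/\partial w_i$ and
\[
\sN=w\cdot\partial+\alpha,\qquad B_i=2w_i\sN-|w|^2\partial_i,\qquad\Omega_{ij}=w_i\partial_j-w_j\partial_i
\]
preserve harmonic functions and belong to $\Psi^1(\Sp)$. The operator $\sN$ is elliptic, and equals $k+\alpha>0$ on harmonics of degree $k$. We use the inner product and norms
\[
(\mu,\mu')=\int_\Sp(\sN\mu)\mu',\qquad|\mu|_k^2=(\sN^k\mu,\sN^k\mu).
\]
For this inner product $B_i$ is the adjoint of $\partial_i$. Indeed, if $\mu'$ is a harmonic of degree $k+1$, then $w_i\mu'-|w|^2\partial_i\mu'/(2k+2+2\alpha)$ is a harmonic of degree $k+2$. Summing over repeated indices, direct computation gives
\begin{equation}\label{EqnAlgebra}
B_iB_i=0,\qquad[\partial_i,B_j]=2\delta_{ij}\sN-2\Omega_{ij},\qquad B_j\partial_i-B_i\partial_j=-2(\sN-1)\Omega_{ij}.
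\end{equation}

Now let $Y$ be an open subset of a Riemannian $d$-manifold, let $P_2=\Delta+V$, and let $P_1$ be another real second order operator. We view functions on the unit sphere bundle $\Sp Y$ as sections of a bundle with fiber $C^\infty(\Sp)$. The Levi-Civita connection $\nabla$ acts on them by horizontal differentiation, and the operators above are parallel. Indices refer to orthonormal frames. Write $\|\mu\|_k^2=\int_Y|\mu(x)|_k^2\,dV$.

Let $r$ be a function with $0<r\leq r_*$. Call a tensor $Q$ \emph{small} if
\[
|Q|\lesssim r^{3/2},\qquad|\nabla^jQ|\lesssim r^{9/4}\quad(j\geq1).
\]
We use the same word for a family of operators in $\Psi^k(\Sp)$ if these bounds hold in each seminorm. We assume:
\begin{enumerate}[(S1)]
\item For $x\in Y$, the injectivity radius at $x$ exceeds $2$. On the ball of radius $2$ about $x$, we have $r\approx r(x)$, the sectional curvatures are at most $-r^2$, and $V$ and the curvature tensor $R$ are small.
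\item The coefficients of $P_1-P_2$ are small on $Y$, where only $j\leq6$ is required.
\item $\|rf\|_{L^2}\lesssim\|\nabla f\|_{L^2}$ for $f\in C_c^\infty(Y)$.
\end{enumerate}
We take $r_*$ sufficiently small, depending on the implicit constants.

If $P_2u=0$ near the closed unit ball about $x$, put $\underline u(x,w)=u(\exp_xw)$ for $|w|=1$. Then $\nabla_i\underline u=du(J_i(1))$, where $J_i$ is the Jacobi field along $\tau\mapsto\exp_x\tau w$ with $J_i(0)=e_i$ and $J_i'(0)=0$. Work in normal coordinates at $x$. By the Jacobi equation, $J_i(1)-e_i$ and the coefficients of $P_2-\Delta_w$ are $O(r^{3/2})$ in $C^\infty$. Their horizontal derivatives are $O(r^{9/4})$, since each term in them contains a derivative of $R$ or $V$, or two small factors. The Dirichlet-to-Neumann map of the unit ball depends smoothly on the coefficients, as an element of $\Psi^1(\Sp)$, by the usual parametrix construction. Hence
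\[
\nabla_i\underline u=(\partial_i+C_i)\underline u,\qquad C_i\in\Psi^1(\Sp)\text{ small}.
\]
Set $D_i=\nabla_i+B_i+C_i^*$, so that $\nabla_i(\mu,\underline u)=(D_i\mu,\underline u)$. Write $P_k=a^{ij}\nabla_i\nabla_j+b^i\nabla_i+c$, and define $L_k=a^{ij}D_iD_j+b^iD_i+c$. Then
\begin{equation}\label{EqnLift}
P_k(\mu,\underline u)=(L_k\mu,\underline u),\quad k=1,2.
\end{equation}

\begin{prop}\label{PropSphere}
For $\mu\in C_c^\infty(\Sp Y)$, we have $\|r\mu\|_{3/2}\lesssim\|L_1\mu\|_0$.
\end{prop}

The proof rests on the following lemma. Set $X=B_i\nabla_i$ and $\mathcal Q(\mu)=\|\nabla\mu\|_{1/2}^2+\|r\mu\|_{3/2}^2$.

\begin{lemma}\label{LemmaPestov}
$\|X\mu\|_0^2-\|X^*\mu\|_0^2\gtrsim\mathcal Q(\mu)$.
\end{lemma}
\begin{proof}
We have $X^*=-\partial_i\nabla_i$ and $\sR_{ij}:=\nabla_i\nabla_j-\nabla_j\nabla_i=-(R(e_i,e_j)w)\cdot\partial$. By \eqref{EqnAlgebra},
\[
[X^*,X]=-[\partial_i,B_j]\nabla_i\nabla_j-B_j\partial_i\sR_{ij}=\sN(-2\nabla_i\nabla_i+\Omega_{ij}\sR_{ij}).
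\]
Let $v$ be the gradient of $\sN\mu$ along $\Sp$. Integration by parts on $\Sp$ gives
\[
(\sN\Omega_{ij}\sR_{ij}\mu,\mu)=-2\int_\Sp\sec(w,v)|v|^2\geq2r^2\int_\Sp|v|^2.
\]
This controls $r^2|\mu|_{3/2}^2$, apart from the component of degree zero. The term $-2\sN\nabla_i\nabla_i$ contributes $2\|\nabla\mu\|_{1/2}^2$, which controls that component by (S3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropSphere}]
Since $B_iB_i=0$, we may write
\[
L_1=\Delta'+2X+A,\qquad\Delta'=\nabla_ia^{ij}\nabla_j,\qquad A=A^i\nabla_i+A^0,
\]
with $A^i\in\Psi^1$ and $A^0\in\Psi^2$ small. The operator $A^*$ has the same form, and $\Delta'$ is symmetric. So $[L_1^*,L_1]-4[X^*,X]$ is a combination of
\[
[\Delta',X],\quad[\Delta',A],\quad[X^*,A],\quad[A^*,A]
\]
and their adjoints. Expand these, recalling that the $a^{ij}$ are scalars in each fiber. Every term has total order at most three, and at most two horizontal derivatives. Every term also contains a derivative of a coefficient, or a curvature factor, or a commutator of two fiber operators of which one is small. A term with no horizontal derivative contains a derivative of a small quantity or a product of two small quantities. Thus
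\[
[L_1^*,L_1]-4[X^*,X]=M^{ij}\nabla_i\nabla_j+M^i\nabla_i+M^0.
\]
Here $M^{ij},\nabla M^{ij}\in\Psi^1$ and $M^i\in\Psi^2$ are $O(r^{3/2})$, while $M^0\in\Psi^3$ is $O(r^{9/4})$. After one integration by parts, the quadratic form of the right side is at most a constant times
\[
\int_Y\Big(r^{3/2}|\nabla\mu|_{1/2}^2+r^{3/2}|\nabla\mu|_{1/2}|\mu|_{3/2}+r^{9/4}|\mu|_{3/2}^2\Big)dV\lesssim r_*^{1/4}\mathcal Q(\mu).
\]
By Lemma \ref{LemmaPestov}, $\|L_1\mu\|_0^2\geq\|L_1\mu\|_0^2-\|L_1^*\mu\|_0^2\gtrsim\mathcal Q(\mu)$.
\end{proof}

\section{A Local Uniqueness Result}
Let $g_1,g_2$ be metrics on a ball $B\subset\R^d$ about $0$ which agree on $E=B\cap\{x_d<0\}$.

\begin{defn}
A \emph{mixed kernel} is a real separate solution $K$ for $\Delta_{g_1},\Delta_{g_2}$, defined on $(E\times B)\cup(B\times E)$ minus the diagonal, such that $\Delta_{g_2}K(x,\cdot)=\delta_x$ for each $x\in E$.
\end{defn}

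\begin{thm}\label{ThmLocal}
If a mixed kernel exists, then near $0$ there is a diffeomorphism $F$, equal to the identity on $E$, with $F^*g_2=g_1$.
\end{thm}

We first construct $F$, and then a family of shrinking spheres. The theorem will follow from two lemmas about these spheres.

\subsection{The Choice of Coordinates}
By Corollary \ref{CorCross}, for $x$ near $0$ the function $K(x,\cdot)$ is $g_2$-harmonic in $B'$ outside the compact convex set
\[
Z_x=\{x\}\cup\{y:c|x-y|\leq\min(x_d,y_d)\}.
\]
Let $u$ be $g_2$-harmonic near the closure of a smooth domain $D$ with $Z_x\subset D\Subset B'$. Set
\begin{equation}\label{EqnFlux}
T_xu=\int_{\partial D}\big(u\,\partial_\nu K(x,\cdot)-K(x,\cdot)\,\partial_\nu u\big)\,dS_{g_2}.
\end{equation}
By Green's formula this does not depend on $D$. We may keep $D$ fixed as $x$ varies, so $T_xu$ is $g_1$-harmonic in $x$. For $x\in E$ we have $T_xu=u(x)$. In particular $T_x1=1$ for all $x$ near $0$, by unique continuation.

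Let $\sH$ be the Hilbert space of $L^2$ $g_2$-harmonic functions on a fixed small ball about $0$. Perturbing harmonic polynomials shows that $\sH$ realizes every $2$-jet at $0$ allowed by the equation. Let $\ev_y\in\sH^*$ be evaluation at $y$. Then $y\mapsto\ev_y$ is an immersion near $0$, the map $x\mapsto T_x\in\sH^*$ is smooth, and $T_x=\ev_x$ on $\overline E$. The implicit function theorem gives a smooth $F$ such that $T_x-\ev_y$ is orthogonal to the vectors $\partial_{y_i}\ev_y$ at $y=F(x)$. It is the identity on $E$, so it is a diffeomorphism near $0$.

Replace $g_1$ by $F_*g_1$ and $K(x,y)$ by $K(F^{-1}x,y)$, shrinking $B'$ and $c$. We now have
\begin{equation}\label{EqnOrth}
\sE(x):=T_x-\ev_x\ \perp\ \partial_{x_i}\ev_x,\quad 1\leq i\leq d,
\end{equation}
and we must show $g_1=g_2$ near $0$. Put $P_2=\Delta_{g_2}$ and $P_1=\vartheta\Delta_{g_1}$. The function $\vartheta>0$ is chosen so that the principal coefficient $h$ of $H=P_1-P_2$ has zero $g_2$-trace. We write $|\nabla^jH|$ for the size of the $j$th derivatives of the coefficients of $H$.

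An operator with trace-free principal part which annihilates all harmonic $2$-jets at a point vanishes there. So near $0$ the coefficients of $H$ are smooth linear combinations of $Hu_1,\ldots,Hu_k$, for suitable $u_i\in\sH$. Since $Hu=-P_1(\sE(\cdot)u)$, we get
\begin{equation}\label{EqnHE}
\sum_{j\leq6}|\nabla^jH(x)|\lesssim\sum_{j\leq8}\|\nabla^j\sE(x)\|.
\end{equation}

\subsection{Shrinking Spheres}
Let $g=e^{-2Lx_d}g_2$, with $L$ so large that $\{x_d\geq0\}$ is strictly convex at $0$. Take normal coordinates $z$ for $g$ at $0$, and $\kappa>0$, such that $z_d\geq2\kappa|z|^2$ on $\{x_d\geq0\}$ near $0$. Set $s=z_d-\kappa|z|^2$. Then
\begin{equation}\label{EqnDepth}
s\gtrsim x_d+|x|^2\quad\text{on }\{x_d\geq0\}.
\end{equation}
Since $H=0$ on $E$, we have $|\nabla^jH|\lesssim s^k$ on $\{x_d\geq 0\}$, for all $j,k$.

Cut off $g-dz^2$ outside a small ball. This extends $g$ to $\R^d$ with bounded curvature and small Christoffel symbols, so that $-\Hess s\geq\kappa g$ everywhere. For $\gh=e^{2\omega}g$ and $g$-orthonormal $e_1,e_2$,
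\[
e^{2\omega}\sec_{\gh}(e_1,e_2)\leq\sec_g(e_1,e_2)-\Hess\omega(e_1,e_1)-\Hess\omega(e_2,e_2).
\]
Hence we can fix $A$ with the following property. If $\omega$ is a convex function of $s$ with derivative at most $-A$, and $r=e^{-\omega}$, then $\gh=r^{-2}g$ is complete and has sectional curvatures at most $-r^2$. By the Cartan--Hadamard theorem, its exponential maps are diffeomorphisms.

Let $p=64+4d$ and $\varepsilon=2/p$. Fix a smooth convex nondecreasing $\Theta$, with bounded derivatives, such that $\Theta=0$ on $(-\infty,0]$ and $\Theta(1/2)=p$. For $0<\eta<\ell$ and $\sigma\geq1/\ell$, set
\[
\omega_\sigma=-As-\log(M_2\ell)+\int_{1/\ell}^\sigma\Theta\big(2-\lambda s+(\lambda\eta-1)_+\big)\frac{d\lambda}\lambda.
\]
This defines $r=r_\sigma$, $\gh=\gh_\sigma$ and a distance $\hat d_\sigma$. We work with $x$ in $\mathcal X=\{s<2M_1\ell\}$, intersected with a fixed small ball about $0$. The constants are chosen in the order $M_1,M_2,\ell,\beta,\eta$, with $\eta<\beta/10$; the constant $\beta$ appears in (R5). Put
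\[
S=\max\Big(\frac1\ell,\ \min\Big(\sigma,\frac1{(s-\eta)_+}\Big)\Big).
\]
The following hold near $0$, with implicit constants independent of $\ell,\beta,\eta,\sigma$.
\begin{enumerate}[(R1)]
\item $r_\sigma$ decreases continuously in $\sigma$, and tends to $0$ where $s\leq\eta$. If $\sigma=1/\ell$ or $s\geq2\ell$, then $r_\sigma=M_2\ell e^{As}$.
\item $|\nabla^j\omega|\lesssim S^j$ for $j\geq 1$, and $r\lesssim\ell(\ell S)^{-p}\leq1/S$. Also $r\approx r(x)$ within distance $c/S(x)$ of $x$.
\item On $\{s\geq2\eta\}$, the function $\omega_\sigma$ is the same for all $\eta$ and all $\sigma\geq1/\eta$.
\item If $\ell$ is small, then $|\nabla^jH|\leq r^d$ for $j\leq6$, at each point of $\mathcal X$ where $s\geq2\eta$, and on all of $\mathcal X$ when $\sigma\leq1/\eta$.
\item If $\beta$ is small in terms of $\ell$, then $1/(3\beta)\leq S\leq r^{-\varepsilon}$ whenever $s\leq3\beta$ and $\sigma\geq1/\eta$.
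\end{enumerate}
Indeed, the integrand vanishes for $\lambda\geq2S$, and $\Theta\geq p$ for $1/\ell\leq\lambda\leq S/2$. Since $1/S$ is Lipschitz, this gives (R2), and then (R5). If $s\geq2\eta$ or $\sigma\leq1/\eta$, only $\lambda\leq1/\eta$ contributes, and the argument of $\Theta$ is $2-\lambda s$. This gives (R3). It also gives $r\gtrsim s^{\Theta(2)}$ on $\mathcal X\cap\{s>0\}$, and so (R4). Property (R1) is immediate.

We will prove, by continuity in $\sigma$, that
\begin{equation}\label{EqnBoot}
|\nabla^jH|\leq r_\sigma^{(d+1)/2}\quad\text{on }\mathcal X\cap\{s\leq2\eta\},\quad j\leq6.
\end{equation}
If this holds for one $\sigma$, it holds for all smaller $\sigma$.

\begin{lemma}\label{LemmaSlide}
If \eqref{EqnBoot} holds, then $K$ extends from a neighborhood of $\mathcal X\times\partial B'$ to a separate solution near $\{(x,y)\in\mathcal X\times B':\hat d_\sigma(x,y)\geq1\}$.
\end{lemma}
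\begin{proof}
The closed $\gh$-unit ball about $x$ is an embedded ball of diameter $O(\ell)$. Its complement in $B'$ is connected, so extensions are unique. By \eqref{EqnDepth}, $|x-y|\lesssim\min(s(x),s(y))$ when $x_d\geq 0$ and $y\in Z_x$, and hence $s(y)\approx s(x)$. Choose $M_1$ so that $Z_x\subset\{s\geq2\ell\}$ when $s(x)\geq M_1\ell$. By (R1), for large $M_2$ the open unit ball about $x\in\mathcal X$ contains $Z_x$ in each of these cases: $\sigma=1/\ell$, or $s(x)\geq M_1\ell$, or $x\in E$. In these cases there is nothing to prove. The remaining $x$ lie in a compact subset of $\mathcal X$.

The set of $\sigma'\in[1/\ell,\sigma]$ for which $K$ extends to $\{\hat d_{\sigma'}>1\}$ is thus nonempty, and it is closed. It suffices to show that, for such $\sigma'$, the kernel extends across each point $(x_0,y_0)$ of the smooth hypersurface $\{\hat d_{\sigma'}=1\}$. These local extensions glue by unique continuation, and compactness then allows us to increase $\sigma'$.

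We work in the metric $\gh$. At the midpoint of the segment from $y_0$ to $x_0$, exponentiate the hyperplane normal to the segment. Let $\phi$ be the signed distance from the resulting hypersurface, with $\phi(x_0)=\frac12=-\phi(y_0)$. There are no focal points on the segment, so $\phi$ is smooth near it, and $\phi(x)-\phi(y)\leq\hat d(x,y)$ near $(x_0,y_0)$. By Corollary \ref{CorHartogs}, we need only show that $\phi-\frac12$ is a Carleman weight for $P_1$ at $x_0$, and that $-\phi-\frac12$ is one for $P_2$ at $y_0$.

Along the segment, $\Hess\phi$ annihilates the tangent. Its normal part $\mathcal S$ satisfies $\mathcal S'+\mathcal S^2\geq r^2$ and vanishes at the midpoint. By Riccati comparison, $\mathcal S<0$ at $y_0$, which gives \eqref{EqnWeight} there. By (R2), $r\approx r(x_0)$ on a final piece of the segment of length $\gtrsim1$, so $\mathcal S\gtrsim r(x_0)^2$ at $x_0$. Passing from the connection of $\gh$ to that of the corresponding metric for $P_1$ changes $\Hess\phi(x_0)$ by
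\[
O\big(r|\nabla h|+rS|h|\big).
\]
Where (R4) applies, this is $O(r^3)$. Elsewhere it is $O(r^{3-\varepsilon})$, by \eqref{EqnBoot} and (R5). Since $r\lesssim\ell$, condition \eqref{EqnWeight} holds at $x_0$ when $\ell$ is small.
\end{proof}

\begin{lemma}\label{LemmaImprove}
Let $\beta$ be small. If $\sigma\geq1/\eta$ and \eqref{EqnBoot} holds, then $|\nabla^jH|\leq Cr_\sigma^{d/2+3/4}$ on $\mathcal X\cap\{s\leq2\eta\}$ for $j\leq6$, where $C$ does not depend on $\eta$ or $\sigma$.
\end{lemma}
\begin{proof}
Write $\gh=\tilde r^{-2}g_2$, so that $\tilde r\approx r$. Set $\hat P_k=\tilde r^{\alpha+2}P_k\tilde r^{-\alpha}$. Then $\hat P_2=\Delta_{\gh}+V$ with $V=\tilde r^{\alpha+2}\Delta_{g_2}\tilde r^{-\alpha}$. We apply Section \ref{SecSphere} to $\gh$, $\hat P_1$, $\hat P_2$ on $Y=\mathcal X\cap\{s<2\beta\}$.

By (R2), the $j$th derivatives of $V$ and of the curvature, measured with $\gh$, are $O((rS)^{2+j})$. Those of the coefficients of $\hat P_1-\hat P_2$ are $O((rS)^jr^{(d+1)/2})$ for $j\leq 6$. As $rS\leq r^{1-\varepsilon}$, we obtain (S1) and (S2), with $r_*\to0$ as $\beta\to0$. In terms of $g$, condition (S3) reads $\int r^{2-d}f^2\lesssim\int r^{2-d}|\nabla f|^2$. It follows by integration by parts from $\mathrm{div}(-r^{2-d}\nabla s)\geq\kappa r^{2-d}$.

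By Lemma \ref{LemmaSlide}, the flux \eqref{EqnFlux} may be taken through the $\gh$-unit sphere about $x$. It is then defined for every $u$ harmonic near the closed unit ball, and is still annihilated by $P_1$. Express $\partial_\nu u$ through the Dirichlet-to-Neumann map of the ball. We obtain $\mu,\mu^0\in C^\infty(\Sp Y)$ with
\[
(\mu,\underline{\tilde r^\alpha u})(x)=\tilde r(x)^\alpha T_xu,\qquad(\mu^0,\underline{\tilde r^\alpha u})(x)=\tilde r(x)^\alpha u(x).
\]
The traces of such $u$ are dense, as one sees by solving Dirichlet problems on slightly larger balls. So \eqref{EqnLift} gives $L_1\mu=0=L_2\mu^0$. Put $\nu=\mu-\mu^0$. Then $\nu=0$ over $E$, and $L_1\nu=(L_2-L_1)\mu^0$. The sections $\mu^0$, $D_i\mu^0$, $D_iD_j\mu^0$ represent derivatives at the center of the ball, so they are bounded by interior estimates. Hence $|L_1\nu|_0\lesssim r^{(d+1)/2}$.

Let $\chi(s)$ equal $1$ for $s\leq\beta$ and $0$ for $s\geq\frac32\beta$. By \eqref{EqnDepth}, $\chi\nu$ has compact support. By (R3), $[L_1,\chi]\nu$ does not depend on $\eta$ or $\sigma$. Since $dV_{\gh}\approx r^{-d}dx$, we conclude that $\|L_1(\chi\nu)\|_0\leq C$. Proposition \ref{PropSphere} gives
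\begin{equation}\label{EqnNuBound}
\int_{\mathcal X\cap\{s\leq\beta\}}r^{2-d}|\nu|_{3/2}^2\,dx\leq C.
\end{equation}

The functional $\sE(x)$ is integration against a measure supported within $O(r)$ of $x$, of total variation $O(|\nu(x)|_{3/2})$. Its total mass is $T_x1-1=0$. By Taylor's formula, $\sE(x)$ lies within $O(r^2|\nu|_{3/2})$ of the span of the $\partial_{x_i}\ev_x$. So \eqref{EqnOrth} gives $\|\sE\|\lesssim r^2|\nu|_{3/2}$.

Let $x_d\geq0$ and $s(x)\leq2\eta$. Consider the ball about $x$ of radius $\delta=c\,r(x)^\varepsilon$, on which $r\approx r(x)$ and $s\leq\beta$. By \eqref{EqnNuBound}, the $L^2$ norm of $\sE$ on this ball is $O(r^{d/2+1})$. But $\sE$ is a fixed smooth function. Comparing it with its Taylor polynomial, for each $J>8$ we get
\[
\|\nabla^j\sE(x)\|\leq C_J\big(\delta^{-j-d/2}r^{d/2+1}+\delta^{J-j}\big),\quad j\leq8.
\]
Since $\varepsilon(8+d/2)=1/4$, this is $O(r^{d/2+3/4})$ for large $J$. Now use \eqref{EqnHE}.
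\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLocal}]
If $s\leq2\eta$ and $\sigma\geq1/\eta$, then $S\geq1/\eta$, so $r\leq\eta^{p/2}$. Fix $\eta$ so small that Lemma \ref{LemmaImprove} improves \eqref{EqnBoot} by a factor $\frac12$. The set of $\sigma\geq1/\eta$ for which \eqref{EqnBoot} holds is closed, and contains $1/\eta$ by (R4). It is open, because $\mathcal X\cap\{x_d\geq0,\ s\leq2\eta\}$ is compact. Letting $\sigma\to\infty$, we find that $H=0$ near $0$. Thus $\vartheta\Delta_{g_1}=\Delta_{g_2}$. The principal parts give $g_1=\vartheta g_2$, and the first order parts then give $\alpha\nabla\vartheta=0$. Hence $\vartheta=1$.
\end{proof}

\section{Completion of the Proofs}
Let $\Gamma$ be a solution of \eqref{EqnRic}, and let $P$ be the Laplacian of $dt^2+g(t)$. The equation says that, for every $u$,
\begin{equation}\label{EqnFactor}
v=\varrho\,\partial_tu+\Gamma u\quad\text{satisfies}\quad\partial_tv-\Gamma\varrho^{-1}v=\varrho Pu.
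\end{equation}
Put $W(s,t)=\widetilde U(t,s)^\top$, so that $\partial_sW=\Gamma\varrho^{-1}W$ and $\partial_tW=-W\Gamma\varrho^{-1}$. For two solutions, put $\Xi=\Gamma_1-\Gamma_2$.

Equation \eqref{EqnRic} and the principal symbol determine the full symbol of $\Gamma(t)$ recursively. It is therefore the symbol of the Dirichlet-to-Neumann map of $dt^2+g(t)$. So, by \cite[Section 1]{LU}, if $\Xi(0)$ is smoothing then $g_1(t)$ and $g_2(t)$ have the same Taylor series at $t=0$.

\begin{proof}[Proof of Theorem \ref{ThmOneSided}]
The necessity of \eqref{EqnOneSided} follows from Lemma \ref{LemmaStrip} below. Conversely, assume \eqref{EqnOneSided}. Then $\Xi(0)=RU_2(a,0)$ with $R$ bounded on $L^2$. So the pseudodifferential operator $\Xi(0)$ is smoothing, and the Taylor series agree. Extend both metrics smoothly to $E=N\times(-\delta,0)$ by the same family $g(t)$.

Given $f\in C_c^\infty(N\times(-\delta,\epsilon))$, we define $u=G_jf$ in three steps.
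\begin{enumerate}[(i)]
\item Solve $\partial_tv-\Gamma_j\varrho_j^{-1}v=\varrho_jf$ backwards on $[0,\epsilon]$, with $v(\epsilon)=0$.
\item Solve $Pu=f$ on $E$, with $u=0$ at $t=-\delta$ and $\varrho\,\partial_tu+\Gamma_j(0)u=v(0)$ at $t=0$.
\item Continue $u$ by solving $\varrho_j\partial_tu+\Gamma_ju=v$ forwards on $[0,\epsilon]$.
\end{enumerate}
Steps (i) and (iii) are parabolic problems. Step (ii) is an elliptic boundary problem. It is coercive for small $\delta$, by G{\aa}rding's inequality and the bound $\|u(0)\|^2\lesssim\delta\|\partial_tu\|^2_{L^2(E)}$. By \eqref{EqnFactor}, $P_jG_jf=f$, and uniqueness in each step gives $G_jP_jf=f$. So the kernel $G_j(x,y)$, taken with respect to Riemannian volume, is a fundamental solution in each variable.

If $f$ is supported in $E$, then $v=0$, and so $u_2=G_2f$ has $u_2(a)=U_2(a,0)u_2(0)$. On $E$, the difference $G_1f-G_2f$ solves problem (ii) for $\Gamma_1$, with no source and with boundary datum $-\Xi(0)u_2(0)=-Ru_2(a)$. Let $\mathcal P$ be the solution operator of that problem. Then on $E\times E$,
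\[
G_1(x,y)-G_2(x,y)=Q(x,y):=-\Big[\mathcal PR\big(G_2(\cdot,y)|_{t=a}\big)\Big](x).
\]
The right side makes sense for $x\in E$ and all $y\in N\times(-\delta,a)$, and is a separate solution there. Define $K=G_1$ for $y\in E$, and $K=G_2+Q$ for $x\in E$. The real part of $K$ is a mixed kernel near each point of $N\times\{0\}$. The isometry given by Theorem \ref{ThmLocal} is the identity on $E$, so it preserves the geodesics normal to $N\times\{0\}$. It is therefore the identity. As $N$ is compact, $g_1(t)=g_2(t)$ for small $t$.
\end{proof}

To reach the exact depth, we show that the hypothesis can be moved inwards.

\begin{lemma}\label{LemmaStrip}
On $L^2$, the operator $W_j(0,b)$ is injective and $U_j(b,0)$ has dense range. If $g_1=g_2$ on $[0,b]$, then $\Xi(b)$ is bounded on $L^2$,
\[
\Xi(0)=W_1(0,b)\,\Xi(b)\,U_2(b,0),
\]
and there are bounded operators $J,J'$ with $W_2(0,b)=W_1(0,b)J$ and $W_1(0,b)=W_2(0,b)J'$.
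\end{lemma}
\begin{proof}
Suppose $v(s)=W(s,b)f$ vanishes at $s=0$. Solve $\varrho\,\partial_tu+\Gamma u=v$ with $u(0)=0$. By \eqref{EqnFactor}, $u$ is harmonic with zero Cauchy data. So $u=0$, $v=0$ and $f=0$. The same argument for $\Gamma^\top$ shows that $U(b,0)^\top$ is injective.

Now suppose $g_1=g_2$ on $[0,b]$. Then $\Xi(b)\in\Psi^0$, and $\partial_t\Xi=\Gamma_1\varrho^{-1}\Xi+\Xi\varrho^{-1}\Gamma_2$ on $[0,b]$. So $W_1(0,t)\Xi(t)U_2(t,s)$ is constant in $t\in[s,b]$, that is,
\[
W_1(0,s)\,\Xi(s)=W_1(0,b)\,\Xi(b)\,U_2(b,s).
\]
Taking $s=0$ gives the formula for $\Xi(0)$. Next, differentiating $W_1(0,s)W_2(s,b)$ in $s$ gives
\begin{align*}
W_2(0,b)-W_1(0,b)&=\int_0^bW_1(0,s)\,\Xi(s)\varrho^{-1}W_2(s,b)\,ds\\
&=W_1(0,b)\,\Xi(b)\int_0^bU_2(b,s)\varrho^{-1}W_2(s,b)\,ds.
\end{align*}
This gives $J$, and exchanging the two solutions gives $J'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBM}]
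Condition \eqref{EqnTest} says that $\Xi(0)=W_2(0,a)RU_2(a,0)$ with $R$ bounded. If $g_1=g_2$ on $[0,a]$, this holds with $R=J'\Xi(a)$.

Conversely, assume \eqref{EqnTest}. By Theorem \ref{ThmOneSided}, there is a largest $b\in(0,a]$ with $g_1=g_2$ on $[0,b]$. Lemma \ref{LemmaStrip} gives
\[
W_1(0,b)\,\Xi(b)\,U_2(b,0)=W_1(0,b)\,JW_2(b,a)RU_2(a,b)\,U_2(b,0),
\]
and so $\Xi(b)=JW_2(b,a)RU_2(a,b)$. If $b<a$, this is \eqref{EqnOneSided} at time $b$, and Theorem \ref{ThmOneSided} contradicts the choice of $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmUnique}]
Theorem \ref{ThmBM} gives $g_1=g_2$ on $[0,\epsilon]$. Then $\Xi(t)=0$ by Lemma \ref{LemmaStrip}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorNonExist}]
Take $\psi\neq0$ in the range of $U(\epsilon,0)^\top$. If $\Gamma(0)+\langle\cdot,\psi\rangle\phi$ is the initial value of a solution, then \eqref{EqnOneSided} holds. By Theorems \ref{ThmOneSided} and \ref{ThmBM}, $\phi\in W(0,1/k)L^2$ for some $k$. Each of these ranges is a countable union of bounded subsets of $C^\infty(N)$, so their union is meagre.
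\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSupport}]
Put $\Xi=\Lambda_1-\Lambda_2$. We may assume $\overline O$ lies in the interior of $M_2$.

Assume (i), and identify $\Omega$ with its image. Take $\chi$ vanishing near $Z$, with $1-\chi\in C_c^\infty(O)$. On $M_1$, the function $v=u_f^1-\chi u_f^2$ has zero boundary values and $\Delta v=-[\Delta,\chi]u_f^2$. Green's formula gives $\langle\Xi f,f\rangle=\int(v+\chi u_f^2)\Delta v$. By elliptic estimates this is $O(\|u_f^2\|^2_{L^2(O)})$.

Now assume (ii). Let $I_Of=u_f^2|_O$. Since $\Xi$ is symmetric, $\Xi=I_O^\top RI_O$ with $R$ bounded on $L^2(O)$. In particular $\Xi$ is smoothing. By \cite{LU}, we can attach the same exterior collar $E$ smoothly to both manifolds. Let $G_j$ be the Dirichlet Green's operators of the enlarged manifolds. Let $\Lambda_E$ be the Dirichlet-to-Neumann map of $E$ at $N$, with zero data on the outer boundary.

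For $f$ supported in $E$, the function $(\Lambda_E+\Lambda_j)(G_jf|_N)$ does not depend on $j$. Together with Green's formula, this gives, for $f,h\in C_c^\infty(E)$,
\[
\int_E(G_1f-G_2f)h\,dV=\langle\Xi\,G_1f,G_2h\rangle=\big\langle\big(\Xi-\Xi(\Lambda_E+\Lambda_1)^{-1}\Xi\big)G_2f,\,G_2h\big\rangle.
\]
The last operator has the form $I_O^\top R'I_O$. So on $E\times E$,
\[
G_1(x,y)=G_2(x,y)+\big\langle R'G_2(\cdot,y),G_2(\cdot,x)\big\rangle_{L^2(O)}.
\]
The right side is defined for all $x,y\notin\overline O$. Exhaust $\Omega$ by connected sets, let $O$ shrink to $Z$, and use unique continuation. We obtain a kernel $\widetilde G$ on $(\Omega\cup E)^2$ which equals $G_1$ on $E\times E$ and is a fundamental solution of $\Delta_{g_2}$ in each variable.

Define $\iota_1(x)=G_1(x,\cdot)|_E$ and $\iota_2(y)=\widetilde G(y,\cdot)|_E$. By unique continuation and the form of the singularity at the pole, these maps are injective immersions and are nonzero at interior points. On the outer boundary, $\iota_1=0$. Consider the open set on which $F=\iota_1^{-1}\circ\iota_2$ is defined and is a local isometry. Let $\sU$ be the union of its components which meet $E$. Then $F$ is injective and is the identity on $E$. By unique continuation, $G_1(Fx,Fy)=\widetilde G(x,y)$ on $\sU\times\sU$. It remains to show that $\sU=\Omega\cup E$.

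If not, there is a small geodesic ball $\sB\subset\sU$ with a boundary point $y_*\in\Omega\setminus\sU$. As $F$ is Lipschitz on $\sB$, it has a limit $x_*$ at $y_*$. Since $\iota_1(x_*)=\iota_2(y_*)\neq0$, the point $x_*$ is interior to the enlarged manifold. Pairing $\iota_1$ and $\iota_2$ with $d$ generic test functions gives coordinates near $x_*$ and $y_*$ in which $F$ is the identity on $\sB$. Set $K=G_1$ for $y\in\sB$, and $K=\widetilde G$ for $x\in\sB$. After flattening $\partial\sB$, this is a mixed kernel. Theorem \ref{ThmLocal} extends $F|_\sB$ to an isometry near $y_*$, and $\iota_1\circ F=\iota_2$ there by unique continuation. Hence $y_*\in\sU$, a contradiction.
\end{proof}

\section{Non-uniqueness}
In this section we prove Theorem \ref{ThmDegM}. Let $g_0$ be the round metric and $D=\sqrt{-\Delta_{g_0}}$. The nonzero eigenvalues of $D$ are $\kappa_k=\sqrt{k(k+n-1)}$, $k\geq1$. We compare the constant solution $D$ with
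\[
g(t)=c(t)^{-2}g_0,\qquad\Gamma(t)=c^{1-n}\kappa_k(1+e_k)\text{ on the }k\text{th eigenspace},
\]
where $c(0)=1$ and $\Gamma(t)1=0$. Introduce a new time by $d\tau=c^{m-1}dt$, and let primes denote $\tau$ derivatives. Put $v=(n-1)c'/c$ and $\mu_k=m\kappa_k^{m-1}$. Then \eqref{EqnDegM} becomes
\begin{equation}\label{EqnModes}
e_k'=\mu_ke_k+v+N_k,\qquad N_k=\mu_kq(e_k)+ve_k,\qquad q(e)=\frac{(1+e)^m-1-me}m.
\end{equation}
We seek $v\not\equiv0$ such that all the solutions with $e_k(0)=0$ stay small. What makes this possible is that $\mu_k\gtrsim k^2$, so $\sum1/\mu_k<\infty$.

\begin{lemma}\label{LemmaBiorth}
There are $M>0$ and real smooth functions $\theta_0\not\equiv0,\theta_1,\theta_2,\ldots$ on $[0,\infty)$ with $\int_0^\infty e^{-\mu_j\tau}\theta_k\,d\tau=\delta_{jk}$ for $j\geq1$, $k\geq0$. With $\rho=e^{-M/\tau}$ and $\mu_0=0$, they satisfy
\[
|\theta_k^{(i)}|\leq C_i\,e^{\frac{19}8\sqrt{M\mu_k}}\rho,\quad i\geq 0.
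\]
\end{lemma}
\begin{proof}
Let $\Pi(z)=\prod_{j\geq1}(1-z/\mu_j)$. For some $C$, both $\Pi(z)$ and $\Pi(z)/(z-\mu_k)$ are $O(e^{C\sqrt{|z|}})$, and $|\Pi'(\mu_k)|\geq e^{-C\sqrt{\mu_k}}$. For the last bound, use $|1-\mu_k/\mu_j|\geq|j-k|/2k$ when $j\leq2k$, and $\mu_k/\mu_j\leq\min(\frac12,nk^2/j^2)$ when $j>2k$. For $\mathrm{Re}\,z>0$ set
\[
\hat\theta_0(z)=\Pi(z)e^{-18C\sqrt z},\qquad\hat\theta_k(z)=\frac{\hat\theta_0(z)}{\hat\theta_0'(\mu_k)(z-\mu_k)}.
\]
Since $\mathrm{Re}\sqrt z\geq\sqrt{|z|/2}$, we have $|\hat\theta_k(z)|\lesssim\exp(19C\sqrt{\mu_k}-16C\,\mathrm{Re}\sqrt z-\frac13C\sqrt{|z|})$. Let $\theta_k$ be the inverse Laplace transform of $\hat\theta_k$. Integrating along $\mathrm{Re}\,z=(8C/\tau)^2$ gives the bound, with $M=64C^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDegM}]
Consider continuous $(v,e_1,e_2,\ldots)$ on $[0,\infty)$, with the norm
\[
\sup_\tau\rho^{-1}|v|+\sup_{k,\tau}\rho^{-1}\mu_k^{1/2}|e_k|.
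\]
On the ball of radius $\delta'\leq 1$ we have $|N_k|\lesssim\delta'^2\rho^2$. Define a map by
\[
v^*=\delta\theta_0-\sum_{k\geq1}\theta_k\int_0^\infty e^{-\mu_k\tau}N_k\,d\tau,\qquad e_k^*(\tau)=\int_0^\tau e^{\mu_k(\tau-\tau')}(v^*+N_k)\,d\tau'.
\]
We have $\int_0^\infty e^{-\mu_k\tau}\rho^2\,d\tau\lesssim e^{-\frac52\sqrt{M\mu_k}}$, and $\frac52>\frac{19}8$. So $v^*$ is smooth with bounded derivatives, and $|v^*|\lesssim(\delta+\delta'^2)\rho$.

By construction $\int_0^\infty e^{-\mu_k\tau}(v^*+N_k)\,d\tau=0$, so in $e_k^*$ we may replace $\int_0^\tau$ by $-\int_\tau^\infty$. The function $\mu_k\tau+M/\tau$ is convex, with its minimum at $\tau_k=\sqrt{M/\mu_k}$, and has slope at least $\frac34\mu_k$ beyond $2\tau_k$. Use the first formula for $\tau\leq\tau_k$ and the second for $\tau\geq\tau_k$. This gives $|e_k^*|\lesssim(\delta+\delta'^2)\mu_k^{-1/2}\rho$. The same estimates show that the map has Lipschitz constant $O(\delta')$. If $\delta'$ is a large multiple of $\delta$, and $\delta$ is small, there is a fixed point. It solves \eqref{EqnModes} with $e_k(0)=0$ and $v=\delta\theta_0+O(\delta^2)\not\equiv0$. The $e_k$ vanish for as long as $v$ does, so after a translation we may assume $0\in\supp v$.

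It remains to check that $\Gamma(t)$ is pseudodifferential. For $0\leq x\leq1/\mu_1$, the equation
\[
e(\tau,x)=-\int_0^\infty e^{-\lambda}\big[q(e)+xv(1+e)\big](\tau+x\lambda,x)\,d\lambda
\]
has a unique small bounded solution. Thus $e(\tau,0)=0$ and $e(\tau,1/\mu_k)=e_k(\tau)$. Differentiate the equation repeatedly, first in $\tau$ and then in $x$. At each step the new derivative appears on the right with a small coefficient, so $e$ is smooth with bounded derivatives. Hence $\kappa\big(1+e(\tau,m^{-1}\kappa^{1-m})\big)$ is a classical symbol in $\kappa$, with leading term $\kappa$, depending smoothly on $\tau$. A classical symbol of order one, applied to $D$, lies in $\Psi^1$ and has the expected principal symbol \cite{Sz}. So $\Gamma$ is a solution of \eqref{EqnDegM} with $\Gamma(0)=D$, and its metric is not constant on any interval $[0,\epsilon]$.
\end{proof}

\begin{thebibliography}{DMMN25}
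\small
\bibitem[DKN21]{DKN} T.~Daud\'e, N.~Kamran, and F.~Nicoleau, \emph{Stability in the inverse Steklov problem on warped product Riemannian manifolds}, J. Geom. Anal. \textbf{31} (2021).
\bibitem[DMMN25]{DMMN} T.~Daud\'e, F.~Maci\`a, C.~Mero\~no, and F.~Nicoleau, \emph{The spectrum of Dirichlet-to-Neumann maps for radial conductivities}, arXiv:2510.22585.
\bibitem[FR71]{FR} H.~O. Fattorini and D.~L. Russell, \emph{Exact controllability theorems for linear parabolic equations in one space dimension}, Arch. Rational Mech. Anal. \textbf{43} (1971), 272--292.
\bibitem[HU13]{HU} B.~Harrach and M.~Ullrich, \emph{Monotonicity-based shape reconstruction in electrical impedance tomography}, SIAM J. Math. Anal. \textbf{45} (2013), 3382--3403.
\bibitem[H\"or63]{Ho} L.~H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.
\bibitem[LTU03]{LTU} M.~Lassas, M.~Taylor, and G.~Uhlmann, \emph{The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary}, Comm. Anal. Geom. \textbf{11} (2003), 207--221.
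\bibitem[LU89]{LU} J.~M. Lee and G.~Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. \textbf{42} (1989), 1097--1112.
\bibitem[Ope26]{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem[PSU15]{PSU} G.~P. Paternain, M.~Salo, and G.~Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. \textbf{363} (2015), 305--362.
\bibitem[Sim99]{Si} B.~Simon, \emph{A new approach to inverse spectral theory, I. Fundamental formalism}, Ann. of Math. \textbf{150} (1999), 1029--1057.
\bibitem[Str15]{St} B.~Street, \emph{Differential equations with a difference quotient}, arXiv preprint, 2015.
\bibitem[Str26]{St2} B.~Street, \emph{Non-uniqueness for a differential equation with a difference quotient}, arXiv:2605.04810.
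\bibitem[Stz72]{Sz} R.~S. Strichartz, \emph{A functional calculus for elliptic pseudo-differential operators}, Amer. J. Math. \textbf{94} (1972), 711--722.
\end{thebibliography}

\end{document}
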